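\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\IR}{\mathbb R}
\newcommand{\IE}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\tF}{\widetilde F}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}
\title{Collisions and electromagnetic mass in the particle approximation of the relativistic Vlasov-Maxwell dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We derive the relativistic Landau (Belyaev-Budker) collision operator, with its Coulomb logarithm, as a correction to the mean field limit of $N$ rigid charges coupled to the Maxwell field in three dimensions. The dynamics is deterministic, the initial data are independent, and the radius is $r=N^{-\gamma}$ with $\gamma<1/5$. The law of one particle is the regularized Vlasov-Maxwell density, plus a term of order $1/(Nr)$ due to Abraham's electromagnetic mass, plus the collision term of order $\log(1/r)/N$. The last term is identified whenever colliding characteristics almost never meet again, which is automatic for short times. For $\gamma<1/4$ we also prove a central limit theorem.
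\end{abstract}

\section{Introduction}
This paper concerns the relation between the electrodynamics of $N$ classical charges and the relativistic Vlasov-Maxwell system
\begin{equation}\label{VM}
\begin{split}
&\partial_tf+v(\xi)\cdot\nabla_xf+L_\xi F\cdot\nabla_\xi f=0,\\
&\partial_tE-\nabla\times B=-j[f],\qquad \nabla\cdot E=\rho[f],\\
&\partial_tB+\nabla\times E=0,\qquad\qquad \nabla\cdot B=0 .
\end{split}
\end{equation}
Here $x,\xi\in\IR^3$, $F=(E,B)$, and
\[
v(\xi)=\frac{\xi}{\xi_0},\quad \xi_0=\sqrt{1+|\xi|^2},\quad L_\xi F=E+v(\xi)\times B,\quad (\rho[f],j[f])=\int(1,v)f\,\dd\xi .
\]

Kinetic theory regards \eqref{VM} as the first term of an expansion in $1/N$. The following terms should describe the action of each charge on itself and the close encounters between charges. For the latter, Belyaev and Budker \cite{BB} found the relativistic form of Landau's collision operator. Kiessling and Elskens \cite{KE} outline a program for obtaining finite-$N$ corrections to \eqref{VM} from microscopic dynamics.

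For the Maxwell field, the rigorous results we know concern the first term only. Golse \cite{Golse} proved the mean field limit for a fixed regularization. Lazarovici \cite{Laz} obtained \eqref{VM} itself from the Abraham model of rigid charges with radius $N^{-\gamma}$, $\gamma<1/12$. A combined non-relativistic limit is treated in \cite{CLPY}, and fluctuations for a scalar wave field with fixed cut-off in \cite{EKR}.

More is known for instantaneous forces. The cut-offs of \cite{LP,FP} for the Coulomb force were recently removed, for short times, by He and Lin \cite{HL}. Fluctuations are described in \cite{BH} for smooth forces and in \cite{DJ} for singular ones. For fixed smooth potentials, the $1/N$ correction was derived by Duerinckx \cite{Due} and related to the Lenard-Balescu operator by Duerinckx and Saint-Raymond \cite{DSR}. The Landau operator has been obtained as a consistency result in the weak coupling limit \cite{BPS} and from a truncated hierarchy \cite{VW}.

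We work with the model and the initial conditions of \cite{Laz} and show that the law of one particle is
\[
f^r+\frac1{Nr}\,g^{\rm mass}+\frac{\log(1/r)}N\,g^{\rm coll}+o\Big(\frac{\log N}N\Big).
\]
Here $f^r$ solves the regularized version of \eqref{VM}, $g^{\rm mass}$ is the response of \eqref{VM} to the electromagnetic mass, and $g^{\rm coll}$ is its response to the Belyaev-Budker operator. To our knowledge, this is the first derivation of that operator from the coupled equations for particles and field. The plasma may be large, inhomogeneous and far from equilibrium. The result concerns bounded times and radii above the interparticle distance. It does not reach the kinetic time scale, and it is not a cut-off-free statement like \cite{HL}.

We expand the solution in the initial measure, as in \cite{BH,CST,Due}. The obstacle is that the derivatives in the direction of single particles diverge as $r\to0$. We therefore group the particles into independent blocks of slightly more than $r^{-3}$ members. In the directions of these blocks the higher derivatives are \emph{small}. The coefficient of $1/N$ is then an average over dressed test particles in the sense of Rostoker \cite{Ros}, and we compute its two divergent parts.

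\subsection{Structure of the paper}
Sections \ref{sec:field} and \ref{sec:micro} introduce the fields and the microscopic theory. The theorem is stated in Section \ref{sec:results}. Section \ref{sec:cor} collects facts about the macroscopic equations, and Section \ref{sec:strategy} formulates the two main steps of the proof. The first is carried out in Sections \ref{sec:global} and \ref{sec:blocks}, the second in Section \ref{sec:dressed}. They are combined in Section \ref{sec:proof}.

\section{Field representation}\label{sec:field}
Fix a real, radial form factor $\chi\in C_c^\infty(\IR^3)$, supported in the unit ball, with $\int\chi=1$. It may change sign. Put
\[
\chi_r=r^{-3}\chi(\cdot/r),\qquad \varkappa_r=\chi_r*\chi_r,\qquad G(x)=\frac1{4\pi|x|}.
\]
A tilde on a field denotes convolution in $x$ with $\varkappa_r$.

Let $W_r(t,x)$, $t\ge0$, solve the wave equation with $W_r(0)=0$ and $\partial_tW_r(0)=\varkappa_r$. It is radial in $x$ and supported in $||x|-t|\le2r$. Moreover,
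\begin{equation}\label{W}
W_r(t,x)=r^{-2}W_1(t/r,x/r),\qquad W_r(t,x)=\frac{\Lambda_r(|x|-t)}{|x|}\quad\text{for }|x|\ge2r .
\end{equation}
Here $\Lambda_r=r^{-1}\Lambda_1(\cdot/r)$ is smooth and supported in $[-2r,2r]$, and all derivatives of $W_1$ are bounded.

\subsection{Li\'enard-Wiechert fields}
Let $y:[0,T]\to\IR^3$ be a curve with speed less than $1$, and set $y(s)=y(0)$ for $s<0$. Let $F[y]$ solve Maxwell's equations with a unit point charge on $y$ and initial value $(-\nabla G(\cdot-y(0)),0)$. The retarded potentials give
\begin{equation}\label{LW}
\tF[y](t,x)=\int_{-\infty}^t\big(-\nabla W_r-\dot y(s)\,\partial_tW_r,\ \nabla W_r\times\dot y(s)\big)(t-s,x-y(s))\,\dd s .
\end{equation}
The force on a particle of velocity $v'=v(\xi')$ is therefore
\begin{equation}\label{LWforce}
L_{\xi'}\tF[y]=\int_{-\infty}^t\big[(v'\cdot\dot y-1)\nabla W_r-\dot y\,(\partial_tW_r+v'\cdot\nabla W_r)\big](t-s,x-y(s))\,\dd s .
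\end{equation}
Uniform motion with velocity $v$ produces the boosted Coulomb potential:
\begin{equation}\label{boost}
\int_0^\infty W_r(\tau,x+v\tau)\,\dd\tau=\varkappa_r*G_v(x),\qquad G_v(x)=\frac1{4\pi\sqrt{(1-|v|^2)|x|^2+(v\cdot x)^2}} .
\end{equation}

\section{Microscopic theory (Abraham model)}\label{sec:micro}
Let $f_0\in C_c^\infty(\IR^6)$ be a probability density and $S=\supp f_0$. Let $F_{in}=(E_{in},B_{in})\in\bigcap_kH^k(\IR^3)$ satisfy $\nabla\cdot E_{in}=\rho[f_0]$ and $\nabla\cdot B_{in}=0$. In the mean field scaling, the Abraham model \cite{Abr,Spohn} reads
\begin{equation}\label{Abraham}
\begin{split}
&\dot x_i=v(\xi_i),\qquad \dot\xi_i=L_{\xi_i}(\chi_r*F^N)(t,x_i),\\
&\partial_tE^N-\nabla\times B^N=-\frac1N\sum_{i=1}^Nv(\xi_i)\chi_r(x-x_i),\qquad\partial_tB^N+\nabla\times E^N=0 .
\end{split}
\end{equation}
We write $\mu^N_t=\frac1N\sum_i\delta_{(x_i(t),\xi_i(t))}$. The initial points $z_i=(x_i(0),\xi_i(0))$ are independent with law $f_0$. As in \cite{Laz}, the initial field is
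\[
E^N(0)=\chi_r*\big(E_{in}-\nabla G*\rho[\mu^N_0-f_0]\big),\qquad B^N(0)=\chi_r*B_{in}.
\]
It satisfies the Gauss constraints, and these are propagated.

\subsection{The regularized Vlasov-Maxwell system}
Let $F^{\rm free}$ be the vacuum solution with initial value $(E_{in}+\nabla G*\rho[f_0],B_{in})$. For a finite signed measure $\mu$ on $S$, define $Z^\mu(t,z)=(X^\mu,\Xi^\mu)$, $z\in S$, by $Z^\mu(0,z)=z$ and
\begin{equation}\label{Lag}
\dot X^\mu=v(\Xi^\mu),\quad\dot\Xi^\mu=L_{\Xi^\mu}\tF^\mu(t,X^\mu),\quad F^\mu=F^{\rm free}+\int F[X^\mu(\cdot,z)]\,\mu(\dd z).
\end{equation}
For fixed $r$, formula \eqref{LW} turns \eqref{Lag} into a Volterra equation in $C([0,T]\times S;\IR^6)$. Its nonlinearity is smooth with bounded derivatives. Hence there is a unique solution, and by the implicit function theorem it depends smoothly on $\mu$ in total variation norm. Since $\mu$ enters only through integrals of continuous functions, the derivatives $D^m$ with respect to $\mu$ are integrals of continuous kernels against the directions.

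Let $f^\mu_t$ be the image of $\mu$ under $Z^\mu(t,\cdot)$. The choice $\mu=\mu^N_0$ gives \eqref{Abraham}, with $f^\mu_t=\mu^N_t$ and $F^N=\chi_r*F^\mu$. The choice $\mu=f_0$ gives the solution $(f^r,F^r)$ of the \emph{regularized Vlasov-Maxwell system}, which is \eqref{VM} with the force $L_\xi F$ replaced by $L_\xi\tF$. Its characteristic flow $Y^r=(y^r,\eta^r)$ preserves volume. The index $r=0$ refers to \eqref{VM}.

We also use the equation of motion in the form
\begin{equation}\label{second}
\ddot X=\mathsf A(\dot X)\tF(t,X),\qquad\mathsf A(v)F=\sqrt{1-|v|^2}\,(I-v\otimes v)(E+v\times B).
\end{equation}

\section{Statement of the results}\label{sec:results}
Throughout, $(f,F)$ is a smooth solution of \eqref{VM} on $[0,T]$ with data $(f_0,F_{in})$. We assume that $f$ has compact support and that $F\in C([0,T];H^k)$ for all $k$. Such a solution exists as long as the momenta stay bounded \cite{GS}. The preprint \cite{OAI}, which we do not use, asserts that it exists for every $T$.

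The corrections solve the linearized system
\begin{equation}\label{lin}
\begin{split}
&\partial_tg+v\cdot\nabla_xg+L_\xi F\cdot\nabla_\xi g+L_\xi\mathcal F\cdot\nabla_\xi f=\mathcal S,\\
&\partial_t\mathcal E-\nabla\times\mathcal B=-j[g],\qquad\partial_t\mathcal B+\nabla\times\mathcal E=0,
\end{split}
\end{equation}
where $\mathcal F=(\mathcal E,\mathcal B)$, $g(0)=g_0$ and $\mathcal F(0)=(-\nabla G*\rho[g_0],0)$.

\begin{Definition}
\begin{enumerate}[1)]
\item $g^{\rm coll}$ solves \eqref{lin} with $g_0=0$ and with the Belyaev-Budker operator as source:
\[
\mathcal S=Q(f,f)=\nabla_\xi\cdot\int\mathsf B(\xi,\xi')\big(f(\xi')\nabla_\xi f(\xi)-f(\xi)\nabla_{\xi'}f(\xi')\big)\,\dd\xi'.
\]
With $\Gamma=\xi_0\xi_0'-\xi\cdot\xi'$, the kernel is
\begin{equation}\label{kernel}
\mathsf B=\frac{\Gamma^2\big[(\Gamma^2-1)I-\xi\otimes\xi-\xi'\otimes\xi'+\Gamma(\xi\otimes\xi'+\xi'\otimes\xi)\big]}{8\pi\,\xi_0\xi_0'\,(\Gamma^2-1)^{3/2}} .
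\end{equation}
\item Let $m_e=\frac12\int\varkappa_1G\,\dd x$ be the electrostatic energy of $\chi$, and put
\begin{gather*}
U(v)=2m_e\frac{\operatorname{artanh}|v|}{|v|},\qquad P(v)=-\tfrac12\nabla_v\big[(1-|v|^2)U(v)\big],\\
J(v)=-2\big(U(v)-U(0)\big)\frac v{|v|^2}.
\end{gather*}
Then $g^{\rm mass}$ solves \eqref{lin} with
\[
\mathcal S=\nabla_\xi\cdot\big(f\,(L_\xi F\cdot\nabla_\xi)P(v(\xi))\big),\qquad g_0=-\nabla_\xi\cdot\big(f_0J(v(\xi))\big).
\]
\item $g^{\rm fl}$ solves \eqref{lin} with $\mathcal S=0$, where $g_0$ is the centred Gaussian field with covariance $\IE\la g_0,\phi_1\ra\la g_0,\phi_2\ra=\operatorname{Cov}_{f_0}(\phi_1,\phi_2)$.
\end{enumerate}
\end{Definition}

Here $P(v)=\frac43m_ev+O(|v|^3)$ is Abraham's field momentum. The source in 2) is the first-order effect of replacing $\dot\xi=L_\xi F$ by $\frac{\dd}{\dd t}(\xi+P/(Nr))=L_\xi F$. The vector $J/(Nr)$ is the impulse a particle receives while its initial electrostatic field adjusts to its motion.

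\begin{Definition}\label{def:nr}
The solution is \emph{non-refocusing} if the following holds for almost all $(t,x,\xi,\xi')$ with $(x,\xi),(x,\xi')\in\supp f_t$. The characteristics through these two points have different positions at every time $s\in[0,T]$, $s\ne t$.
\end{Definition}

\begin{Theorem}\label{main}
Let $r=N^{-\gamma}$ with $\gamma>0$, let $\phi\in C_c^\infty(\IR^6)$ and $0<t\le T$.
\begin{enumerate}[a)]
\item Let $\gamma<1/3$ and $\epsilon>0$. There is $c>0$ such that for large $N$, with probability at least $1-e^{-N^c}$,
\[
\max_i\sup_{s\le T}\big|(x_i(s),\xi_i(s))-Y^r(s,z_i)\big|\le N^\epsilon(Nr)^{-1/2}.
\]
\item If $\gamma<1/4$, then $\sqrt N\,\la\mu^N_t-f^r_t,\phi\ra\to\la g^{\rm fl}_t,\phi\ra$ in law, jointly for finitely many pairs $(t,\phi)$.
\item If $\gamma<1/5$, then
\begin{equation}\label{expansion}
\IE\la\mu^N_t,\phi\ra=\Big\la f^r_t+\frac1{Nr}\,g^{\rm mass}_t+\frac{\log(1/r)}N\,g^{\rm coll}_t,\ \phi\Big\ra+\mathcal R_N
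\end{equation}
with $\mathcal R_N=O(\log N/N)$. If the solution is non-refocusing, then $\mathcal R_N=o(\log N/N)$.
\end{enumerate}
\end{Theorem}

\begin{Remarks}
\begin{enumerate}[1)]
\item By symmetry, $\IE\mu^N_t$ is the law of a single particle.
\item Suppose $\int e^{ik\cdot x}\chi\,\dd x=1+O(|k|^\ell)$. This always holds for $\ell=2$, and for any given $\ell$ it can be arranged by combining dilates of $\chi$. Then $f^r=f+O(r^\ell)$ by Lemma \ref{lem:reg}. So $f^r$ may be replaced by the Vlasov-Maxwell solution $f$ in b) if $\ell\gamma>1/2$, and in c) if $\ell\gamma\ge1$.
\item Every solution is non-refocusing if $T\le\tau_0$, where $\tau_0>0$ is given by Lemma \ref{lem:disp}. For longer times, let $y(s;t,x,\xi)$ be the position at time $s$ of the characteristic through $(t,x,\xi)$. It suffices that $\partial_\xi y(s;t,x,\xi)$ has rank at least two for $s\ne t$ and $(x,\xi)\in\supp f_t$. Indeed, for fixed $(t,x,\xi)$ the pairs $(s,\xi')$ giving a second meeting then lie locally in two-dimensional submanifolds, whose projections to $\xi'$ are null sets.
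\end{enumerate}
\end{Remarks}

\section{Corollaries from solution theory}\label{sec:cor}
From now on we take $t=T$ in Theorem \ref{main}, which is no restriction, and $r$ is small. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $N$, $r$ and $z\in S$.

\begin{Lemma}\label{lem:reg}
For every $k$ we have $\|f^r-f\|_{H^k}+\|F^r-F\|_{H^k}\lesssim r^\ell$ on $[0,T]$.
\end{Lemma}
\begin{proof}
The difference $(g,\mathcal F)=(f^r-f,F^r-F)$ vanishes initially. The field $\mathcal F$ solves Maxwell's equations with current $j[g]$, and
\[
(\partial_t+v\cdot\nabla_x+L_\xi\tF^r\cdot\nabla_\xi)g=-L_\xi(\widetilde{\mathcal F}+\tF-F)\cdot\nabla_\xi f .
\]
Let $k\ge4$ and $a=\|g\|_{H^k}+\|\mathcal F\|_{H^k}$. While $a\le1$, the force and hence the momentum support are bounded. In each commutator term of the $H^k$ energy estimate there are two cases. Either $\tF^r$ carries at most $k-2$ derivatives and is bounded, or $g$ carries at most two and is bounded in $L^\infty_xL^2_\xi$. Thus $a(t)\lesssim r^\ell+\int_0^ta$, and Gronwall's lemma closes the argument.
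\end{proof}

In particular, $f^r$, $\tF^r$ and $Y^r$ are smooth uniformly in $r$, and they converge at rate $r^2$. Fix $\bar\xi$ such that all momenta in $Y^r(t,S)$ have modulus at most $\bar\xi-1$, and let $\bar v<1$ be the speed at momentum $\bar\xi$. Let $\Omega$ be a ball containing all points within distance $T+1$ of $\supp\rho[f_0]$.

Choose $\zeta\in C_c^\infty(\IR^3)$ equal to $1$ for $|\xi|\le\bar\xi$. The \emph{adjoint solution} $(\psi^r,e^r,b^r)$ has the value $(\phi,0,0)$ at time $T$ and solves
\begin{equation}\label{adj}
\begin{split}
&(\partial_t+v\cdot\nabla_x+L_\xi\tF^r\cdot\nabla_\xi)\psi^r=\zeta(\xi)\,v\cdot e^r,\\
&\partial_te^r-\nabla\times b^r=\varkappa_r*\int\psi^r\,\nabla_\xi f^r\,\dd\xi,\\
&\partial_tb^r+\nabla\times e^r=\varkappa_r*\int\psi^r\,\nabla_\xi f^r\times v\,\dd\xi .
\end{split}
\end{equation}
The right sides are bounded operators on every $H^k$. By energy estimates and finite speed of propagation, the solution is smooth and compactly supported, uniformly in $r\ge0$. It differs from the solution for $r=0$ by $O(r^2)$ in every $C^k$.

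Let $(g,\mathcal F)$ solve \eqref{lin} in distributions, with $f^r,\tF^r,\widetilde{\mathcal F}$ in place of $f,F,\mathcal F$ in the first line. Suppose that $g$ is supported in $|\xi|\le\bar\xi$. Differentiating $\la g,\psi^r\ra+\la\mathcal F,(e^r,b^r)\ra$ in time gives
\begin{equation}\label{dual}
\la g_T,\phi\ra=\la g_0,\Psi^r\ra+\int_0^T\la\mathcal S,\psi^r\ra\,\dd t,\qquad\Psi^r=\psi^r(0)+G*\nabla\cdot e^r(0).
\end{equation}

\begin{Lemma}\label{lem:disp}
There are $\tau_0,c>0$, independent of $r\ge0$, such that for $|t-s|\le\tau_0$ and $|\xi|,|\xi'|\le\bar\xi$,
\[
|y^r(s;t,x,\xi)-y^r(s;t,x,\xi')|\ge c\,|t-s|\,|\xi-\xi'| .
\]
\end{Lemma}
\begin{proof}
By \eqref{second}, the difference $\delta(s)$ satisfies $|\ddot\delta|\lesssim|\delta|+|\dot\delta|$ and $\delta(t)=0$. Hence $\delta(s)=(s-t)\dot\delta(t)+O(|s-t|^2|\dot\delta(t)|)$. Finally, $\dot\delta(t)=v(\xi)-v(\xi')$, and $v$ is bi-Lipschitz on bounded sets.
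\end{proof}

\section{Strategy of proof}\label{sec:strategy}
Define
\[
\Phi(\mu)=\la f^\mu_T,\phi\ra,\qquad q(\nu)=\tfrac12D^2\Phi(f_0)[\nu,\nu],\qquad\Sigma=\int q(\delta_z)f_0(z)\,\dd z-q(f_0).
\]
Then $\la\mu^N_T,\phi\ra=\Phi(\mu^N_0)$, and $\IE\,q(\mu^N_0-f_0)=\Sigma/N$ by independence. The first step justifies the Taylor expansion of $\Phi$ although $r\to0$.

\begin{Proposition}\label{propA}
Let $\gamma<1/3$. For every $\epsilon>0$,
\begin{align}
\IE\big|\Phi(\mu^N_0)-\Phi(f_0)-D\Phi(f_0)[\mu^N_0-f_0]\big|&\lesssim N^{-1+\epsilon}r^{-2},\label{A1}\\
\big|\IE\Phi(\mu^N_0)-\Phi(f_0)-\Sigma/N\big|&\lesssim N^{-2+\epsilon}r^{-5}.\label{A2}
\end{align}
\end{Proposition}

The second step is deterministic and evaluates the coefficients.

\begin{Proposition}\label{propB}
We have $D\Phi(f_0)[\nu]=\la\nu,\Psi^r\ra$ and
\[
\Sigma=r^{-1}\la g^{\rm mass}_T,\phi\ra+O(\log(1/r)).
\]
For a non-refocusing solution, the last term equals $\log(1/r)\big(\la g^{\rm coll}_T,\phi\ra+o(1)\big)$.
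\end{Proposition}

\section{Global estimates}\label{sec:global}
In this section $r=N^{-\gamma}$, and suprema of fields are taken over $[0,T]\times\Omega$. We write $O(r^{a-})$ for a quantity bounded by $C_\epsilon r^{a-\epsilon}$ for every $\epsilon>0$.

\subsection{Bounds on the field of one charge}
For a curve $y$ put
\[
d=d(t,x)=r+|x-y(t)|,\qquad\mathsf s=\frac1{rd}\,\one\{\,||x-y(0)|-t|\le2r\,\}.
\]
The function $\mathsf s$ accounts for the shock wave emitted at time zero. Below, $\partial^j\tF[y]$ denotes the $j$-th variation of \eqref{LW} with respect to the curve.

\begin{Lemma}\label{lem:one}
Let $y$ lie in $\Omega$, with $|\dot y|\le\bar v$ and $|\ddot y|+|\dddot y|\lesssim1$ on $[0,T]$. Fix $k\ge0$ and $j\ge1$.
\begin{enumerate}[i)]
\item $|\nabla^k\tF[y]|\lesssim r^{-k}(d^{-2}+\mathsf s)$.
\item Let $1\le\lambda\le1/r$. Suppose $\delta_l(0)=\dot\delta_l(0)=0$ and $|\delta_l^{(i)}(s)|\le A_l\lambda^ie^{\lambda s}$ for $i=0,1,2$. Then
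\[
\big|\nabla^k\partial^j\tF[y](\delta_1,\dots,\delta_j)\big|\lesssim r^{1-j-k}\,d^{-3}\,e^{j\lambda t}A_1\cdots A_j .
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
All terms have the form $I=\int\partial^\alpha W_r(t-s,x-y(s))\,c(s)\,\dd s$, with a space-time multi-index $\alpha$. In i) we have $|\alpha|=k+1$, and $c$ is $1$ or a component of $\dot y$. In ii) there are two types, written without component indices:
\begin{itemize}
\item[] $|\alpha|=k+j+1$, with $c=\prod_l\delta_l$ or $c=\dot y\prod_l\delta_l$;
\item[] $|\alpha|=k+j$, with $c=\dot\delta_m\prod_{l\ne m}\delta_l$.
\end{itemize}

Let $C_1$ be large, depending on $\bar v$. If $d\le C_1r$, only $t-s\lesssim r$ contributes. Then $|I|\lesssim r^{-1-|\alpha|}\sup_{s\le t}|c|$, which gives both claims.

If $d>C_1r$, then $t-s$ and $|x-y(s)|$ are comparable to $d$ on the support of the integrand. By \eqref{W},
\[
\partial^\alpha W_r=\sum_{m\le|\alpha|}\Lambda_r^{(m)}(\sigma(s))\,a_{\alpha m}(x-y(s)),\qquad\sigma(s)=|x-y(s)|-(t-s),
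\]
where $a_{\alpha m}$ is smooth and homogeneous of degree $m-|\alpha|-1$. Moreover $\sigma'\ge1-\bar v$, $|\sigma''|\lesssim d^{-1}$ and $|\sigma'''|\lesssim d^{-2}$. Let $p\in\{1,2\}$ with $p\le|\alpha|$. Integrate the $m$-th term by parts $\min(m,p)$ times, and use $\|\Lambda_r^{(n)}\|_{L^1}\lesssim r^{-n}$ and $r\le d$. Up to boundary terms at $s=0$,
\begin{equation}\label{ibp}
|I|\lesssim r^{p-|\alpha|}\,d^{-1-p}\sum_{i\le p}d^{\,i}\sup_{s\le t-c_1d}|c^{(i)}(s)|
\end{equation}
for some $c_1>0$.

For i), take $p=1$ on $s<0$ and on $s>0$ separately. The boundary terms are $O(r^{-k}\mathsf s)$. For ii), take $p=2$ for the first type and $p=1$ for the second. The boundary terms vanish, because $c(0)=0$ in both cases and $\dot c(0)=0$ in the first. The claim follows since $(\lambda d)^ie^{-c_1\lambda d}\lesssim1$.
\end{proof}

\subsection{Law of large numbers}
\begin{Definition}
A probability measure $\mu$ on $S$ is \emph{$\theta$-regular} if, on $[0,T]\times\Omega$,
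\begin{align}
\mu\{z:|y^r(t,z)-x|\le r\}&\le C_0r^3,\label{R1}\\
\Big|\nabla^k\int\tF[y^r(\cdot,z)]\,(\mu-f_0)(\dd z)\Big|&\le\theta r^{1-k},\qquad0\le k\le4 .\label{R2}
\end{align}
Here $C_0$ is a fixed large multiple of $1+\sup_{r,t}\|\rho[f^r_t]\|_\infty$.
\end{Definition}

These measures form a convex set containing $f_0$. If $|X(t,z)-y^r(t,z)|\lesssim r$ for all $z$, then \eqref{R1} implies
\begin{equation}\label{logint}
\int(r+|x-X(t,z)|)^{-3}\,\mu(\dd z)\lesssim\log(1/r).
\end{equation}

\begin{Lemma}\label{lem:LLN}
Let $N^{-1}\le\theta\le1$. The empirical measure of $M$ independent samples from $f_0$ is $\theta$-regular with probability at least $1-N^C\exp(-cMr^3\theta^2)$.
\end{Lemma}
\begin{proof}
Fix $(t,x)$. The function $d^{-2}+\mathsf s$ of $z$ is $O(r^{-2})$. Its square has $f_0$-integral $O(r^{-1})$. Indeed, the spatial densities are bounded, and $\mathsf s$ is supported on a shell of volume $O(r(r+t)^2)$ where $d\gtrsim r+t$.

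By Lemma \ref{lem:one} i) and Bernstein's inequality, \eqref{R2} holds at $(t,x)$ with $\theta/2$ in place of $\theta$, except with probability $C\exp(-cMr^3\theta^2)$. The same inequality gives \eqref{R1} for the ball of radius $2r$. Now take a union bound over a grid of mesh $N^{-C'}$. For large $C'$ both bounds extend to all $(t,x)$, because the derivatives of \eqref{LW} are bounded by powers of $1/r$.
\end{proof}

\subsection{A Gronwall argument}
The use of a weight $\sqrt{\log(1/r)}$ below is taken from \cite{LP,Laz}.

\begin{Proposition}\label{prop:stab}
Fix $\epsilon>0$, and let $\mu$ be $\theta$-regular with $\theta\le N^{-\epsilon}$. For $k\le4$ and $i\le2$,
\[
r^k|\nabla^k(\tF^\mu-\tF^r)|+|\partial_t^i(X^\mu-y^r)|\le\theta\,O(r^{1-}).
\]
All curves $X^\mu(\cdot,z)$ satisfy the hypotheses of Lemma \ref{lem:one}.
\end{Proposition}
\begin{proof}
Let $[0,t_*]$ be the maximal interval on which $|\nabla^k(\tF^\mu-\tF^r)|\le r^{1-k}$ for $k=0,1$. By \eqref{R2}, $t_*>0$. On this interval $|Z^\mu-Y^r|\lesssim r$, so the speeds are at most $\bar v$.

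The smeared current $\varkappa_r*j[f^\mu]$ is bounded by \eqref{R1}. Maxwell's equations then bound $\partial_t\tF^\mu$, and \eqref{second} bounds $\ddot X^\mu$ and $\dddot X^\mu$. Thus Lemma \ref{lem:one} and \eqref{logint} apply to all convex combinations of $X^\mu$ and $y^r$.

Put $A=\sup_{t\le t_*}e^{-\lambda t}\|(\tF^\mu-\tF^r)(t)\|_\infty$ and $\delta=X^\mu-y^r$. For $\lambda$ larger than a constant, \eqref{second} gives
\begin{equation}\label{ode}
|\ddot\delta|\lesssim|\delta|+|\dot\delta|+Ae^{\lambda t},\qquad\text{hence}\qquad|\delta^{(i)}|\lesssim A\lambda^{i-2}e^{\lambda t}\quad(i\le2).
\end{equation}
Now write
\[
\tF^\mu-\tF^r=\int\tF[y^r]\,\dd(\mu-f_0)+\int\big(\tF[X^\mu]-\tF[y^r]\big)\,\dd\mu .
\]
By \eqref{R2}, Lemma \ref{lem:one} ii) with $j=1$, and \eqref{logint},
\[
r^k|\nabla^k(\tF^\mu-\tF^r)|\le\theta r+C_2A\lambda^{-2}\log(1/r)\,e^{\lambda t}.
\]
Choose $\lambda^2=2C_2\log(1/r)$. The case $k=0$ gives $A\le2\theta r$. Since $e^{\lambda T}=O(r^{0-})$, the asserted bounds hold up to $t_*$. They strictly improve the bounds defining $t_*$, so $t_*=T$.
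\end{proof}

\subsection{Bounds on the derivatives with respect to the measure}
\begin{Proposition}\label{prop:der}
Let $\mu,\mu_1,\dots,\mu_4$ be $\theta$-regular with $\theta\le N^{-\epsilon}$, and put $\nu_l=\mu_l-f_0$. Then $|D\Phi(\mu)[\nu_1]|\lesssim1$ and
\[
D^m\Phi(\mu)[\nu_1,\dots,\nu_m]=O(r^{1-}),\qquad2\le m\le4 .
\]
\end{Proposition}
\begin{proof}
We omit the index $\mu$ and the directions. By induction on $m\ge1$ we prove
\begin{equation}\label{ind}
\nabla^kD^m\tF=O(r^{1-k-})\quad(k\le4-m),\qquad\partial_t^iD^mX=O(r^{1-})\quad(i\le2).
\end{equation}
Every $D^mX$ vanishes at $t=0$ together with its time derivative. Differentiating the field in \eqref{Lag} gives
\[
D^m\tF=\int\partial\tF[X](D^mX)\,\dd\mu+R_m .
\]
For $m=1$,
\[
R_1=\int\tF[y^r]\,\dd\nu_1+\int\big(\tF[X]-\tF[y^r]\big)\,\dd\nu_1 .
\]
For $m\ge2$, $R_m$ is a sum of integrals of $\partial^j\tF[X](D^{m_1}X,\dots,D^{m_j}X)$, with $j\ge1$ and all $m_i<m$, against $\mu$ or one of the $\nu_l$. Note that $|\nu_l|\le\mu_l+f_0$, so \eqref{logint} holds for $|\nu_l|$. In Lemma \ref{lem:one} ii), used with $\lambda=1$, the $j$ factors $O(r^{1-})$ compensate $r^{1-j-k}$. Together with \eqref{R2} and Proposition \ref{prop:stab}, this yields $\nabla^kR_m=O(r^{1-k-})$.

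Next differentiate \eqref{second}. Apart from the terms linear in $\delta=D^mX$, $\dot\delta$ and $D^m\tF$, we obtain products of $\nabla^kD^{m_0}\tF$, $m_0<m$, with lower derivatives of $(X,\dot X)$. Each product has at least $\max(k,1)$ such factors. By Proposition \ref{prop:stab}, $|\nabla^k\tF|\lesssim r^{1-k}$ for $1\le k\le4$. Hence every product is $O(r^{1-})$, and
\[
|\ddot\delta|\lesssim|\delta|+|\dot\delta|+|D^m\tF(t,X)|+O(r^{1-}).
\]
Put $A=\sup_te^{-\lambda t}\|D^m\tF(t)\|_\infty$, which is finite, with $\lambda$ a large multiple of $\sqrt{\log(1/r)}$. As in \eqref{ode}, $|\delta^{(i)}|\lesssim(A+O(r^{1-}))\lambda^{i-2}e^{\lambda t}$. Lemma \ref{lem:one} ii) and \eqref{logint} give $A\le A/2+O(r^{1-})$. They then give \eqref{ind} for all admissible $k$.

Finally, $\Xi$ is a smooth function of $\dot X$. The derivative $D^m\Phi$ is the sum of $\int D^m(\phi\circ Z)\,\dd\mu$ and of $m$ terms $\int D^{m-1}(\phi\circ Z)\,\dd\nu_l$. So the claim follows from \eqref{ind}.
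\end{proof}

\section{Expansion in independent blocks}\label{sec:blocks}
\begin{proof}[Proof of Proposition \ref{propA}]
Take $\epsilon$ small, $\theta=N^{-\epsilon}$ and $M=\lceil N^{3\epsilon}r^{-3}\rceil\le N$. Divide the particles into $n=\lfloor N/M\rfloor$ blocks of sizes $M_l\in[M,2M]$. Let $\mu_l$ be the initial empirical measure of block $l$, and put $p_l=M_l/N\lesssim1/n$ and $\nu_l=\mu_l-f_0$.

Call a quantity \emph{negligible} if it is $O(N^{-k})$ for all $k$. By Lemma \ref{lem:LLN}, the probability that some $\mu_l$ is not $\theta$-regular is negligible. Set $\bar\nu_l=\nu_l$ if $\mu_l$ is $\theta$-regular, and $\bar\nu_l=0$ otherwise. The measures
\[
\mu^{(l)}=f_0+\sum_{j\le l}p_j\bar\nu_j
\]
are $\theta$-regular by convexity, and $\mu^{(n)}=\mu^N_0$ outside an event of negligible probability. Also $|\Phi|\le\|\phi\|_\infty$ on probability measures.

For any probability measure $\mu'$ on $S$, the measure $f_0+cr^4(\mu'-f_0)$ is $\theta$-regular, by Lemma \ref{lem:one} i). Hence Proposition \ref{prop:der} extends to arbitrary directions $\mu'-f_0$ at the cost of a factor $Cr^{-4}$ each. Now $\IE\bar\nu_l$ is a negligible multiple of such a direction. So, up to negligible errors which we omit, the $\bar\nu_l$ can be treated as centred, and they can be replaced by $\nu_l$ in derivatives at $f_0$.

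Let $K=O(r^{1-})$ bound the derivatives of orders $2,3,4$ in Proposition \ref{prop:der}. Let $\Upsilon$ be a function whose first two derivatives, at regular measures and in regular directions, are bounded by $K$. Telescoping gives
\[
\Upsilon(\mu^{(l)})-\Upsilon(f_0)=\sum_{j\le l}p_jD\Upsilon(\mu^{(j-1)})[\bar\nu_j]+O(K/n).
\]
The summands are martingale differences. Therefore
\begin{equation}\label{tele}
\big|\IE\Upsilon(\mu^{(l)})-\Upsilon(f_0)\big|\lesssim K/n,\qquad\IE\big|\Upsilon(\mu^{(l)})-\Upsilon(f_0)\big|^2\lesssim K^2/n .
\end{equation}

To prove \eqref{A1}, write
\[
\Phi(\mu^{(n)})-\Phi(f_0)-D\Phi(f_0)[\mu^{(n)}-f_0]=\sum_lp_l\big(D\Phi(\mu^{(l-1)})-D\Phi(f_0)\big)[\bar\nu_l]+O(K/n).
\]
The sum is again a martingale. Condition on $\bar\nu_l$ and apply \eqref{tele} to $\Upsilon=D\Phi(\cdot)[\bar\nu_l]$. Each increment has second moment $O(K^2n^{-3})$, so the right side is $O(K/n)$ in $L^2$.

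To prove \eqref{A2}, expand one order further:
\[
\IE\Phi(\mu^{(l)})-\IE\Phi(\mu^{(l-1)})=\tfrac12p_l^2\,\IE D^2\Phi(\mu^{(l-1)})[\bar\nu_l,\bar\nu_l]+O(Kn^{-3}).
\]
By \eqref{tele} for $\Upsilon=D^2\Phi(\cdot)[\bar\nu_l,\bar\nu_l]$, we may replace $\mu^{(l-1)}$ by $f_0$ within the same error. Since $\IE q(\nu_l)=\Sigma/M_l$ and $\sum_lp_l^2/M_l=1/N$, summation gives
\[
\IE\Phi(\mu^{(n)})=\Phi(f_0)+\Sigma/N+O(Kn^{-2}).
\]
Finally, $K/n\lesssim N^{-1+4\epsilon}r^{-2}$ and $K/n^2\lesssim N^{-2+7\epsilon}r^{-5}$, and $\epsilon$ is arbitrarily small.
\end{proof}

\section{Estimates for a dressed particle}\label{sec:dressed}
This section proves Proposition \ref{propB}. Let $\mu=f_0+s\nu$ with small $s$. The difference $(f^\mu-f^r,F^\mu-F^r)$ solves the regularized linearized system with source $-\nabla_\xi\cdot((f^\mu-f^r)L_\xi(\tF^\mu-\tF^r))$. Insert this in \eqref{dual} and compare powers of $s$. We obtain $D\Phi(f_0)[\nu]=\la\nu,\Psi^r\ra$ and
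\begin{equation}\label{q}
q(\nu)=\int_0^T\big\la Df[\nu],\ L_\xi D\tF[\nu]\cdot\nabla_\xi\psi^r\big\ra\,\dd t .
\end{equation}
For $\nu=f_0$, the pair $(Df[\nu],DF[\nu])$ solves the linearized system with smooth data. Energy estimates give $q(f_0)=O(1)$.

Now let $\nu=\delta_z$, and write
\[
(y,\eta)=Y^r(\cdot,z),\qquad v=\dot y,\qquad w(t)=\nabla_\xi\psi^r(t,y(t),\eta(t)).
\]
A second particle will have coordinates $(x,\xi')$, with $v'=v(\xi')$ and $u=v'-v$. We have
\[
Df[\delta_z]=\delta_{(y(t),\eta(t))}+h,\qquad D\tF[\delta_z]=\tF[y]+\tF^{\rm pol}.
\]
The polarization cloud $h$ vanishes initially and solves
\begin{equation}\label{h}
(\partial_t+v'\cdot\nabla_x+L_{\xi'}\tF^r\cdot\nabla_{\xi'})h=-\mathcal U,\qquad\mathcal U=L_{\xi'}(\tF[y]+\tF^{\rm pol})\cdot\nabla_{\xi'}f^r .
\end{equation}
The field $F^{\rm pol}$ solves Maxwell's equations with current $j[h]$ and zero data. As in \eqref{LWforce}, it can be expressed through $W_r$. Thus \eqref{q} becomes
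\begin{equation}\label{split}
q(\delta_z)=\int_0^Tw\cdot L_\eta\tF[y](t,y(t))\,\dd t+\int_0^T\la h,\mathcal V\ra\,\dd t,
\end{equation}
where $\mathcal V=L_{\xi'}(\tF[y]+\tF^{\rm pol})\cdot\nabla_{\xi'}\psi^r+\Theta$ and
\begin{equation}\label{Theta}
\begin{split}
\Theta(s,x,\xi')=\int_s^Tw(t)\cdot\big[&(v(t)\cdot v'-1)\nabla W_r\\
&-v'(\partial_tW_r+v(t)\cdot\nabla W_r)\big](t-s,y(t)-x)\,\dd t .
\end{split}
\end{equation}
The first term in \eqref{split} is the self-force. The two parts of $\mathcal V$ will produce diffusion and friction.

\subsection{Controlling the self-force}
The next computation is classical in substance; see \cite{Abr,KS,Spohn}.

\begin{Lemma}\label{lem:self}
The first term in \eqref{split} equals
\[
\frac1r\Big(w(0)\cdot J(v(0))-\int_0^Tw\cdot\frac{\dd}{\dd t}P(v)\,\dd t\Big)+O(1).
\]
\end{Lemma}
\begin{proof}
By \eqref{LWforce} and scaling, the self-force is $S_1-\dot S_2$. With $\Delta=(y(t)-y(t-r\tau))/r$,
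\begin{align*}
S_1&=r^{-2}\int_0^\infty\big(v(t)\cdot v(t-r\tau)-1\big)\nabla W_1(\tau,\Delta)\,\dd\tau,\\
S_2&=r^{-1}\int_0^\infty v(t-r\tau)\,W_1(\tau,\Delta)\,\dd\tau .
\end{align*}
Only $\tau\le C_3=2/(1-\bar v)$ contributes. By \eqref{boost} and integration over angles,
\[
\int_0^\infty W_1(\tau,v\tau)\,\dd\tau=\int\varkappa_1G_v\,\dd x=U(v),\qquad\int_0^\infty\nabla W_1(\tau,v\tau)\,\dd\tau=0 .
\]
The second identity holds because $\varkappa_1*G_v$ is even. Differentiating the first gives $\nabla U=\int\tau\nabla W_1$ and $\nabla^2U=\int\tau^2\nabla^2W_1$.

For $t\ge C_3r$, Taylor expansion yields $S_2=r^{-1}vU+O(1)$ and
\[
S_1=r^{-1}\big(\tfrac12(1-|v|^2)\nabla^2U\,\dot v-(v\cdot\dot v)\nabla U\big)+O(1).
\]
The bracket minus $\frac{\dd}{\dd t}(vU)$ equals $\frac12\nabla^2[(1-|v|^2)U]\dot v=-\frac{\dd}{\dd t}P(v)$.

For $t=rt'$ with $t'\le C_3$, we have $S_2=O(r^{-1})$. With $v=v(0)$,
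\[
S_1=r^{-2}\int_{t'}^\infty\big((1-|v|^2)\nabla W_1(\tau,v\tau)-\nabla W_1(\tau,vt')\big)\,\dd\tau+O(r^{-1}).
\]
The integral of the leading term over $t$ is $r^{-1}\big((1-|v|^2)\nabla U(v)-\int_0^1\nabla U(\sigma v)\,\dd\sigma\big)$.

Integrate $w\cdot\dot S_2$ by parts, using $S_2(0)=0$. Insert the expansion of $S_2$ and integrate back. This produces the additional initial term $-r^{-1}w(0)\cdot vU$. The total initial impulse is therefore $r^{-1}$ times
\[
(1-|v|^2)\nabla U-vU-\int_0^1\nabla U(\sigma v)\,\dd\sigma .
\]
The explicit form of $U$ gives $(1-|v|^2)\nabla U-vU=-(U-U(0))v/|v|^2$. The last integral equals $(U-U(0))v/|v|^2$. So the expression is $J(v)$.
\end{proof}

\subsection{Controlling radiation, shock waves and polarization}
For functions of $(t,x,\xi')$ define
\[
\mathsf X\mathcal U(z')=\int_0^T|\mathcal U(t,Y^r(t,z'))|\,\dd t,\qquad[\mathcal U]_p=\|\mathsf X\mathcal U\|_{L^p(S)},
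\]
\[
\mathcal Q(\mathcal U,\mathcal V)=\int_S\iint_{0<s<t<T}\mathcal U(s,Y^r(s,z'))\,\mathcal V(t,Y^r(t,z'))\,\dd s\,\dd t\,\dd z' .
\]
By \eqref{h} and conservation of volume, the second term in \eqref{split} is $-\mathcal Q(\mathcal U,\mathcal V)$. Also $|\mathcal Q(\mathcal U,\mathcal V)|\le[\mathcal U]_p[\mathcal V]_{p'}$ for conjugate exponents.

Errors will be bounded by
\[
\mathsf e=d^{-1}+rd^{-3}+\mathsf s+d^{-2}\,\one\{|x-y(0)|\ge t-2r\}.
\]
We write $\mathsf e^*$ for the same function with $(y(0),t)$ replaced by $(y(T),T-t)$ in both indicators.

\begin{Lemma}\label{lem:X}
\begin{enumerate}[i)]
\item For $g=g(t,x)$ we have $[g]_{12/5}\lesssim\|g\|_{L^2([0,T]\times\IR^3)}$.
\item The function
\[
\mathcal J(t,x,\xi')=|x-y(t)|\int_{(t-\tau_0)_+}^t|y^r(s;t,x,\xi')-y(s)|^{-2}\,\dd s
\]
is bounded in $L^{4/3}(\{|\xi'|\le\bar\xi\})$, uniformly in $t$ and $x\ne y(t)$.
\item $[d^{-2}]_2^2\lesssim\log(1/r)$, and $[d^{-2}]_{12/7}+[\mathsf e]_2+[\mathsf e^*]_2\lesssim1$.
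\end{enumerate}
\end{Lemma}
\begin{proof}
Divide $[0,T]$ into intervals of length at most $\tau_0$. For $g\ge0$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{short}
\mathsf Xg(z')^2\lesssim\iint_{0<t-s<\tau_0}g(s,y^r(s,z'))\,g(t,y^r(t,z'))\,\dd s\,\dd t .
\end{equation}
When we integrate this in $z'$, we change variables to $(x,\xi')=Y^r(t,z')$.

i) We use the argument for kinetic Strichartz estimates \cite{CP}. The operator $g\mapsto\int_{|\xi'|\le\bar\xi}g(y^r(s;t,x,\xi'))\,\dd\xi'$ is bounded on $L^1$ and $L^\infty$. By Lemma \ref{lem:disp}, it maps $L^1$ to $L^\infty$ with norm $O(|t-s|^{-3})$. Hence it maps $L^{5/3}$ to $L^{5/2}$ with norm $O(|t-s|^{-3/5})$. Since $|t|^{-3/5}\in L^{5/4}_{\rm loc}$, Young's inequality in time and \eqref{short} give $[g]_2\lesssim\|g\|_{L^{5/3}}$. Apply this to $|g|^{6/5}$ and use $(\mathsf Xg)^{6/5}\lesssim\mathsf X(|g|^{6/5})$.

ii) Let $\rho=|x-y(t)|$. For $t-s\le\rho/4$, the integrand is at most $4\rho^{-2}$. In general, Lemma \ref{lem:disp} shows that the distance is at most $b$ only for $\xi'$ in a set of volume $O((b/(t-s))^3)$. So the $L^{4/3}$ norm of the integrand is $O((t-s)^{-2})$. Now use Minkowski's inequality.

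iii) Suppose $0\le g\le|x-y(t)|^{-2}$. Then \eqref{short} and ii) give
\[
[g]_2^2\lesssim\int_0^T\!\!\int_\Omega\frac{g(t,x)}{|x-y(t)|}\,\dd x\,\dd t .
\]
This proves the first bound. For $g_\rho=\rho^{-2}\one\{|x-y(t)|\le\rho\}$ it gives $[g_\rho]_2\lesssim1$. Also $[g_\rho]_1\lesssim\rho$, so $[g_\rho]_{12/7}\lesssim\rho^{1/6}$. Summation over dyadic $\rho\ge r$ bounds $[d^{-2}]_{12/7}$ and $[rd^{-3}]_2$. The term $d^{-1}$ is covered by i).

For the other two terms of $\mathsf e$, put $\rho_0=r+|y^r(0,z')-y(0)|$. The function $t-|y^r(t,z')-y(0)|$ increases at rate at least $1-\bar v$. The trajectory therefore spends time $O(r)$ in the support of $\mathsf s$, and time $O(\rho_0)$ in $\{|x-y(0)|\ge t-2r\}$. In both sets $t\lesssim d$, and hence $\rho_0\le d+2t\lesssim d$. So these terms contribute $O(1/\rho_0)$ to $\mathsf X\mathsf e$, and this is bounded in $L^2(S)$. For $\mathsf e^*$, reverse time and use conservation of volume.
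\end{proof}

\begin{Lemma}\label{lem:lead}
With derivatives of $f^r$ and $\psi^r$ taken at $(t,x,\xi')$, put
\begin{align*}
\mathsf a&=-(1-v\cdot v')\nabla_{\xi'}f^r-(v\cdot\nabla_{\xi'}f^r)\,u,\\
\mathsf b&=(1-v\cdot v')(w-\nabla_{\xi'}\psi^r)-(v\cdot\nabla_{\xi'}\psi^r)\,u .
\end{align*}
Let $\mathsf k=\nabla G_{v(t)}(x-y(t))\one\{|x-y(t)|\ge r\}$, $\mathcal U_0=\mathsf a\cdot\mathsf k$ and $\mathcal V_0=\mathsf b\cdot\mathsf k$. Then
\[
\mathcal Q(\mathcal U,\mathcal V)=\mathcal Q(\mathcal U_0,\mathcal V_0)+O\big(\sqrt{\log(1/r)}\big),\qquad\mathcal Q(\mathcal U_0,\mathcal V_0)=O(\log(1/r)).
\]
\end{Lemma}
\begin{proof}
Since $|\mathsf k|\lesssim d^{-2}$, it suffices by Lemma \ref{lem:X} iii) to show $[\mathcal U-\mathcal U_0]_2+[\mathcal V-\mathcal V_0]_2\lesssim1$.

\emph{Polarization.} Split $h=h_1+h_2$ according to the two fields in \eqref{h}. By Lemmas \ref{lem:one} i) and \ref{lem:X} iii), $[\tF[y]]_{12/7}\lesssim1$. For a vector field $g(t,x)$, Lemma \ref{lem:X} i) then gives
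\[
\Big|\iint j[h_1]\cdot g\,\dd x\,\dd t\Big|\lesssim[\tF[y]]_{12/7}\,[g]_{12/5}\lesssim\|g\|_{L^2}.
\]
So $j[h_1]$ is bounded in $L^2([0,T]\times\IR^3)$. Next, $\|j[h_2](t)\|_{L^2}\lesssim\|h_2(t)\|_{L^2}\lesssim\int_0^t\|F^{\rm pol}\|_{L^2}$. The energy inequality for Maxwell's equations and Gronwall's lemma give $\|F^{\rm pol}(t)\|_{L^2}\lesssim1$. Hence $[\tF^{\rm pol}]_2\lesssim1$.

\emph{Retarded field.} For $c$ bounded in $C^1([0,T])$ we claim
\begin{equation}\label{near}
\int_0^t(\nabla W_r,\partial_tW_r)(t-s,x-y(s))\,c(s)\,\dd s=c(t)\,(\mathsf k,-v(t)\cdot\mathsf k)+O(\mathsf e).
\end{equation}
If $d\le C_1r$ or $|x-y(0)|\ge t-2r$, both the left side and $\mathsf k$ are $O(d^{-2}+\mathsf s)=O(\mathsf e)$, by the proof of Lemma \ref{lem:one} i).

Otherwise the left side is the convolution of $\varkappa_r$ with the space-time gradient of the Li\'enard-Wiechert potential
\[
\frac{c(s_*)}{4\pi\big(R-(x-y(s_*))\cdot v(s_*)\big)},\qquad R=t-s_*=|x-y(s_*)| .
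\]
In this gradient, the terms containing $\dot c$ or $\dot v$ are $O(1/R)$. The others are those of a uniformly moving charge of strength $c(s_*)$, velocity $v(s_*)$ and present position $y(s_*)+Rv(s_*)$. These three quantities differ from $c(t)$, $v(t)$, $y(t)$ by $O(R)$, $O(R)$, $O(R^2)$, which costs another $O(1/R)$. Since $R$ is comparable to $d$ and the convolution costs $O(rd^{-3})$, we obtain \eqref{near}.

The part $s<0$ of \eqref{LWforce} is supported in $|x-y(0)|\ge t-2r$ and is $O(\mathsf e)$. Thus
\[
L_{\xi'}\tF[y]=-(1-v\cdot v')\mathsf k-v\,(u\cdot\mathsf k)+O(\mathsf e).
\]

\emph{Advanced field.} Apply \eqref{near} to the time-reversed curve. Since $W_r$ is even in $x$ and $G_{-v}=G_v$,
\[
\int_s^T(\nabla W_r,\partial_tW_r)(t-s,y(t)-x)\,c(t)\,\dd t=c(s)\,(-\mathsf k,v(s)\cdot\mathsf k)+O(\mathsf e^*).
\]
The leading contributions of $\partial_tW_r$ and $v\cdot\nabla W_r$ in \eqref{Theta} cancel. So $\Theta=(1-v\cdot v')\,w\cdot\mathsf k+O(\mathsf e^*)$. Lemma \ref{lem:X} iii) completes the proof.
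\end{proof}

\subsection{The Coulomb logarithm}
\begin{Lemma}\label{lem:log}
Let the solution be non-refocusing. For almost every $z\in S$,
\[
\lim_{r\to0}\frac{\mathcal Q(\mathcal U_0,\mathcal V_0)}{\log(1/r)}=\int_0^T\!\!\int m(t,\xi')\,\dd\xi'\,\dd t,
\]
where
\[
m=\int_{S^2}\mathsf b\cdot\nabla G_v(\omega)\int_{-\infty}^0\mathsf a\cdot\nabla G_v(\omega+\sigma u)\,\dd\sigma\,\dd\omega .
\]
In $m$, all coefficients are taken for $r=0$ and at $x=y^0(t,z)$.
\end{Lemma}
\begin{proof}
Consider first the part of $\mathcal Q$ with $t-s\le\tau_0$. Use the variables $(x,\xi')=Y^r(t,z')$. The restriction $z'\in S$ may be replaced by $|\xi'|\le\bar\xi$ and $x\in\Omega$, because $\mathsf a$ vanishes along all other characteristics. Write $x=y(t)+\rho\omega$. The region $\rho\ge1$ contributes $O(1)$. In the region $r\le\rho\le1$ put $\rho=r^\beta$. After division by $\log(1/r)$ we obtain
\[
\int_0^1\!\dd\beta\int\dd t\,\dd\omega\,\dd\xi'\ \rho^2\mathcal V_0(t,x,\xi')\cdot\rho\int_{(t-\tau_0)_+}^t\mathcal U_0\big(s,Y^r(s;t,x,\xi')\big)\,\dd s .
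\]
The integrand is $O(\mathcal J)$, so it is uniformly integrable by Lemma \ref{lem:X} ii).

Fix $0<\beta<1$, $t>0$, and $(\omega,\xi')$ with $u\ne0$ and $\omega$ not parallel to $u$ in the limit $r=0$. Put $s=t+\rho\sigma$. The relative position divided by $\rho$ converges to $\omega+\sigma u\ne0$, locally uniformly in $\sigma$. By Lemma \ref{lem:disp}, its modulus is at least $c|\sigma|-C$, with $c>0$ depending on $u$. The truncation at distance $r$ disappears, since $r/\rho\to0$. Thus the integrand converges to that of $m$, and Vitali's theorem gives the asserted limit for this part.

It remains to show that $t-s>\tau_0$ contributes $o(\log(1/r))$. Let $\mathcal D_\epsilon$ be the compact set of $z'\in S$ such that $|y^0(\cdot,z')-y^0(\cdot,z)|\le\epsilon$ at two times at least $\tau_0$ apart. If $z'\notin\mathcal D_\epsilon$ and $r$ is small, one of the two factors in $\mathcal Q$ is $O(\epsilon^{-2})$. These $z'$ contribute $O(\epsilon^{-2}[d^{-2}]_1)=O(\epsilon^{-2})$.

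By \eqref{short}, the contribution of $\mathcal D_\epsilon$ is at most a constant times
\[
\int_{\mathcal D_\epsilon}(\mathsf Xd^{-2})^2\,\dd z'\lesssim1+\log(1/r)\int_0^1\!\dd\beta\int\mathcal J\,\one\{(x,\xi')\in Y^r(t,\mathcal D_\epsilon)\}\,\dd t\,\dd\omega\,\dd\xi' .
\]
Apply H\"older's inequality and use that $\mathcal D_\epsilon$ is closed. The upper limit of the last integral as $r\to0$ is at most
\[
C\,\big|\{(t,\xi'):(y^0(t,z),\xi')\in Y^0(t,\mathcal D_\epsilon)\}\big|^{1/4}.
\]
As $\epsilon\to0$, this set decreases to a set of pairs $(t,\xi')$ whose characteristic meets $y^0(\cdot,z)$ at a second time. By Definition \ref{def:nr}, Fubini's theorem and conservation of volume, that set is null for almost every $z$.
\end{proof}

\subsection{The collision kernel}
\begin{Lemma}\label{lem:BB}
For $u\ne0$ we have $m=-\nabla_{\xi'}f\cdot\mathsf B(\eta,\xi')\,(w-\nabla_{\xi'}\psi^0)$.
\end{Lemma}
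\begin{proof}
Write $\xi=\eta$, and let $\mathsf R=(I+\xi\otimes\xi)^{1/2}$. Then $\det\mathsf R=\xi_0$ and $G_v(x)=\xi_0/(4\pi|\mathsf Rx|)$.

The integrand of $m$ is homogeneous of degree $-3$ in $\omega$. The integral of such a function over $S^2$ is the coefficient of $\log L$ in its integral over $1<|x|<L$. It therefore transforms under linear maps like a volume integral. With $\hat u=\mathsf Ru/|\mathsf Ru|$,
\[
m=\frac{\xi_0}{16\pi^2|\mathsf Ru|}\int_{S^2}(\mathsf R\mathsf b\cdot\omega)\ \mathsf R\mathsf a\cdot\int_{-\infty}^0\frac{\omega+\sigma\hat u}{|\omega+\sigma\hat u|^3}\,\dd\sigma\,\dd\omega .
\]
Let $\Pi=I-\hat u\otimes\hat u$. The inner integral equals $\Pi\omega/(1-\omega\cdot\hat u)-\hat u$, and
\[
\int_{S^2}\omega\otimes\Big(\frac{\Pi\omega}{1-\omega\cdot\hat u}-\hat u\Big)\dd\omega=\pi\Pi\int_{-1}^1(1+s)\,\dd s=2\pi\Pi .
\]
Hence $m=\mathsf a\cdot\mathsf C\,\mathsf b$, where
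\[
\mathsf C=\frac{\xi_0}{8\pi|\mathsf Ru|}\Big(\mathsf R^2-\frac{\mathsf R^2u\otimes\mathsf R^2u}{|\mathsf Ru|^2}\Big).
\]
Since $\mathsf Cu=0$, the multiples of $u$ in $\mathsf a$ and $\mathsf b$ drop out. Direct calculation gives
\[
\mathsf R^2u=\frac{\xi'-\Gamma\xi}{\xi_0'},\qquad|\mathsf Ru|^2=\frac{\Gamma^2-1}{\xi_0'^2},\qquad1-v\cdot v'=\frac\Gamma{\xi_0\xi_0'} .
\]
Substituting these, we find that $(1-v\cdot v')^2\mathsf C$ is the kernel \eqref{kernel}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
The formula for $D\Phi(f_0)$ was obtained together with \eqref{q}. Integrate \eqref{split} against $f_0$. In Lemma \ref{lem:self} we may replace $Y^r,\psi^r$ by $Y^0,\psi^0$, at a cost $O(r^{-1}r^2)$. The self-force then contributes
\[
\frac1r\Big(\la f_0,J\cdot\nabla_\xi\psi^0(0)\ra-\int_0^T\big\la f,(L_\xi F\cdot\nabla_\xi)P\cdot\nabla_\xi\psi^0\big\ra\,\dd t\Big)+O(1).
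\]
The initial datum of $g^{\rm mass}$ has zero charge density. So by \eqref{dual}, the bracket equals $\la g^{\rm mass}_T,\phi\ra$.

The second term of \eqref{split} is $O(\log(1/r))$ uniformly in $z$, by Lemma \ref{lem:lead}. Suppose now that the solution is non-refocusing. By Lemmas \ref{lem:lead}--\ref{lem:BB} and dominated convergence, the average of this term divided by $\log(1/r)$ tends to
\[
\int_0^T\!\!\iiint f(\xi)\,\nabla_{\xi'}f(\xi')\cdot\mathsf B(\xi,\xi')\big(\nabla_\xi\psi^0(\xi)-\nabla_{\xi'}\psi^0(\xi')\big)\,\dd\xi\,\dd\xi'\,\dd x\,\dd t .
\]
Exchange $\xi$ and $\xi'$ in the second summand. Since $\mathsf B$ is a symmetric matrix and is symmetric in its arguments, the result is $\int_0^T\la Q(f,f),\psi^0\ra\,\dd t$. By \eqref{dual}, this is $\la g^{\rm coll}_T,\phi\ra$.
\end{proof}

\section{Proof of the theorem}\label{sec:proof}
a) We may assume that $\epsilon$ is small. Put $\theta=N^{\epsilon/2}(Nr^3)^{-1/2}$, which is a negative power of $N$ since $\gamma<1/3$. By Lemma \ref{lem:LLN} with $M=N$, the measure $\mu^N_0$ is $\theta$-regular with the required probability. The estimate then follows from Proposition \ref{prop:stab}.

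b) For $\gamma<1/4$, the bound \eqref{A1} is $o(N^{-1/2})$. By Proposition \ref{propB},
\[
\sqrt N\,\la\mu^N_T-f^r_T,\phi\ra-\sqrt N\,\la\mu^N_0-f_0,\Psi^r\ra\longrightarrow0\quad\text{in }L^1 .
\]
Since $\Psi^r\to\Psi^0$ uniformly on $S$, we may replace $\Psi^r$ by $\Psi^0$ with an error that vanishes in $L^2$. The classical central limit theorem applies, also jointly for several such functions. By \eqref{dual}, the limit is $\la g^{\rm fl}_T,\phi\ra$.

c) For $\gamma<1/5$, the bound \eqref{A2} is $o(1/N)$. Inserting Proposition \ref{propB} gives \eqref{expansion}. \qed

\section{Concluding remarks}
Theorem \ref{main} shows how the regularization enters the macroscopic description. The shape of the charges affects the smoothing in $f^r$ and the constant $m_e$. It does not affect the collision operator, which is the Lorentz covariant one although rigid charges are not Lorentz covariant. The logarithm $\log(1/r)$ counts the scales between the radius and the size of the system. At this accuracy, screening and the radiation exchanged between different charges are invisible, by Lemma \ref{lem:lead}. Radiation reaction is contained in the $O(1)$ remainder of Lemma \ref{lem:self}, so it is of order $1/N$ and is not resolved by \eqref{expansion}.

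We do not expect the exponent $1/5$ to be optimal. It comes from Proposition \ref{prop:der}, where forces are estimated pointwise and the short duration of an encounter is not used. Proposition \ref{propB} holds for all small $r$. The physical Coulomb logarithm corresponds to $r$ of order $1/N$, where the electromagnetic mass is of order one. We do not prove the mean field limit in that regime, nor do we reach times of order $N/\log N$, at which collisions would change the distribution at leading order.

\end{document}
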